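\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{algorithmic}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\Cf}{\mathcal C_f}
\newcommand{\cF}{\mathcal F}

\begin{document}
\title[Counting subgraphs in classes with bounded expansion]
{The Optimal Cost of Counting Subgraphs in Classes with Bounded Expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ne\v set\v ril and Ossona de Mendez proved that the copies of a fixed graph can be counted in linear time in a class with bounded expansion. We determine how the running time has to depend on the order $k$ of the pattern. To an expansion function $f$ we associate two exponents $\Phi$ and $\Psi$. We count the copies, induced or not, of an arbitrary pattern in deterministic time $2^{\Phi(O(k))+\Psi(O(k))}n$, and we decide whether there is one in time $2^{\Phi(O(k))}n$. Under the Exponential Time Hypothesis both bounds are optimal whenever $f(r)/(r+1)$ is non-decreasing and at least $32$. In particular, counting takes time $2^{O(k)}n$ in every class with polynomial expansion, and this is best possible in general. For expansion $2^{\Theta(r^a)}$ with $1/2<a<1$, counting is harder than deciding: the optimal exponents are $k(\log\log k)^{2-1/a}$ and $k$.
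\end{abstract}
\maketitle

\section{Introduction}
Let $H$ be a graph of order $k$ and $G$ a graph of order $n$. For planar $G$, Eppstein \cite{Epp} counted the subgraphs of $G$ isomorphic to $H$ in time $k^{O(k)}n$. Ne\v set\v ril and Ossona de Mendez \cite{NO} showed that linear time is possible, for each fixed $H$, in every class with bounded expansion. Dvo\v r\'ak, Kr\'al' and Thomas \cite{DKT} later gave linear time algorithms for all first-order properties in these classes.

The dependence on $k$ is well understood in topologically defined classes. Dorn \cite{Dorn} obtained $2^{O(k)}n$ for planar graphs, and Bonsma \cite{Bon} for graphs of bounded genus. Nederlof \cite{Ned} counts in planar graphs in time $2^{O(k/\log k)}n^{O(1)}$, which matches a lower bound of \cite{BNZ}. In proper minor closed classes the decision problem is solved in time $2^{O(k\log k)}n^{O(1)}$ in \cite{PS}, and in subexponential time for structured patterns in \cite{MPP}.

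For bounded expansion the published bounds are much larger. The algorithms of \cite{NO,Dem} inspect all the $k$-sets of colors of a low tree-depth coloring. The closest earlier work is that of Reidl and Sullivan \cite{RS}, who count induced copies in time $O(4^{k^2}k\,{\rm col}_k(G)^{k^2}n)$, where ${\rm col}_k$ is the strong coloring number.

We determine the right dependence. Let $\Cf$ be the class of all graphs with expansion bounded by $f$, and let $\gamma(s)$ be the number of connected graphs of order $s$ in $\Cf$, up to isomorphism. Put
\begin{equation}\label{eq:def}
\Phi(k)=k\sum_{r=1}^k\frac{\log f(r)}{r^2},\qquad
\Psi(k)=\max_{1\le s\le k}\ \frac ks\,\log\min(\gamma(s),k).
\end{equation}
In $\Cf$ we decide whether $H$ occurs in time $2^{\Phi(O(k))}n$ (Theorem~\ref{th:decide}), and we count its copies in time $2^{\Phi(O(k))+\Psi(O(k))}n$ (Theorem~\ref{th:count}). The algorithms are deterministic, $H$ need not be connected, and the copies may be required to be induced. If $f(r)/(r+1)$ is non-decreasing and at least $32$, both bounds are optimal under the Exponential Time Hypothesis, even among algorithms polynomial in $n$ (Theorem~\ref{th:lower}). For such $f$ the optimal exponents have the following orders (Corollary~\ref{cor:table}).
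\[
\begin{array}{l|c|c}
\log f(r)&\text{deciding}&\text{counting}\\ \hline
O(r^a),\ a<1/2&k&k\\
\Theta(r^a),\ 1/2<a<1&k&k(\log\log k)^{2-1/a}\\
\Theta(r/\log r)&k\log\log k&k\log\log k\\
\Theta(r)&k\log k&k\log k\\
\Theta(r^a),\ a>1&k^a&k^a
\end{array}
\]
The lower bounds concern the whole class $\Cf$, and a subclass may be easier. For sublinear $f$ the algorithms apply, but we do not prove them optimal.

Sections~\ref{sec:grad} and~\ref{sec:basics} contain preliminaries. In Section~\ref{sec:order} we order the vertices of $G$, and in Section~\ref{sec:deco} we show that a part of $H$ can be attached to earlier vertices in few ways. The algorithms follow in Section~\ref{sec:alg} and the lower bounds in Section~\ref{sec:lower}. In Section~\ref{sec:sep} we estimate $\Psi$ by means of separators.

\section{The grad of a graph and the exponents $\Phi$ and $\Psi$}\label{sec:grad}
We use the terminology of \cite{NO}. A {\em ball} is a set of vertices inducing a connected subgraph, and its {\em radius} is that of this subgraph. The {\em quotient} of $G$ by a family of disjoint balls has these balls as vertices, two being adjacent if an edge of $G$ joins them.

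\begin{definition}
The {\em grad} $\nabla_r(G)$ is the largest ratio of edges to vertices in a quotient of $G$ by disjoint balls of radius at most $r$. The class $\Cf$ consists of the graphs with $\nabla_r(G)\le f(r)$ for all $r\ge0$.
\end{definition}

Throughout, $f:\mathbb N\to\mathbb N$ is non-decreasing, $f(0)\ge2$, and $\min(f(r),m)$ is computable in time polynomial in $r+\log m$. Constants may depend on $f$, and logarithms are binary. An integer is {\em dyadic} if it is one of $1,2,4,\dots$

Arguments of $\Phi$ and $\Psi$ are rounded down, and $\Psi(0)=0$. Both $\Phi(k)/k$ and $\Psi(k)/k$ are non-decreasing, so constant factors in front of $\Phi$ or $\Psi$ can be moved into the argument. Also $\Phi(k)\ge k\log f(1)\ge k$. Grouping the terms of \eqref{eq:def} between consecutive powers of two gives, for dyadic $R$,
\begin{equation}\label{eq:dyadic}
\Phi(R)\le R\sum_{r\le R\text{ dyadic}}\frac{\log f(r)}r\le\Phi(2R).
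\end{equation}

\subsection{Three bounds on the grad}
These will be needed for the lower bounds.

\begin{lemma}\label{lem:layers}
Let $V(G)$ be partitioned into a sequence of layers, each edge lying in one layer or in two consecutive ones. If any $6r+2$ consecutive layers induce a graph of tree-width at most $w$, then $\nabla_r(G)\le2w$.
\end{lemma}
\begin{proof}
Group the layers into bands of $2r+1$. Adjacent balls of radius at most $r$ have their centers in equal or consecutive bands. The balls centered in two consecutive bands lie in $6r+2$ layers, so their quotient has at most $w$ edges per vertex. Each ball is counted for two pairs of bands.
\end{proof}

\begin{lemma}\label{lem:blocks}
If $\nabla_r(B)\le d$ for every block $B$ of $G$, then $\nabla_r(G)\le d+1$.
\end{lemma}
\begin{proof}
Take $p$ disjoint balls of radius at most $r$. Suppose that $p_B\ge1$ of them meet $B$. Their intersections with $B$ are balls of radius at most $r$, so $B$ provides at most $\min(dp_B,\binom{p_B}2)\le(d+1)(p_B-1)$ edges of the quotient. The incidence graph of vertices and blocks is a forest, and remains so when two vertices of a block are identified. Hence the incidence graph of balls and blocks is a forest, and $\sum(p_B-1)\le p$.
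\end{proof}

\begin{lemma}\label{lem:subdiv}
Let $G'$ arise from $G$ by subdividing each edge three times. Then $\nabla_0(G')\le2$, and $\nabla_r(G')\le\max(2,\nabla_{r-1}(G))$ for $r\ge1$.
\end{lemma}
\begin{proof}
A ball with no vertex of $G$ has degree at most $2$ in the quotient. Delete these balls. For $r=0$ no edge remains. For $r\ge1$, the remaining balls meet $V(G)$ in balls of $G$, and adjacent balls stay adjacent. The new radii are $0$ if $r=1$, and at most $\lfloor(r+3)/4\rfloor\le r-1$ otherwise.
\end{proof}

\section{Basics}\label{sec:basics}
\subsection{Model of computation}
We use a RAM with words of $O(\log n)$ bits, and assume $k\le n$. Tables with $n^{O(1)}$ cells are initialized lazily \cite[Exercise 2.12]{AHU}, so that only the cells actually used cost time. Isomorphism of vertex-colored graphs of order $k$ can be tested in time $2^{O(k)}$ \cite{BL}.

\subsection{Representative families}
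We need the following standard tool.

\begin{lemma}[\cite{Marx,FLPS}]\label{lem:rep}
From a family of $t$ sets of size at most $p$ one can extract, in deterministic time $(2^pt)^{O(1)}$, a subfamily of at most $4^p$ sets with the following property. Every set of size at most $p$ which is disjoint from some member of the family is disjoint from some member of the subfamily.
\end{lemma}

\section{Ordering the vertices in linear time}\label{sec:order}
In place of the augmentations of \cite{NO} we use an order with small strong coloring numbers \cite{KY}. Polynomial bounds on these numbers were asked for by Joret and Wood (see \cite{ER}) and are the subject of the recent preprint \cite{SC}. We claim no novelty for their existence. We need a single order which serves all the radii and is found in linear time, and we give a full proof.

\subsection{Theory}
An {\em $(r,K)$-fan} is a rooted subtree of $G$ with $K$ distinguished non-root vertices of depth at most $r$, its {\em ends}. Its {\em rays} are the tree paths from the root to the ends. The {\em body} of a ray is the ray without its end. The next proof combines the contraction of fans, as in the closure lemma of \cite{Dra}, with sampling in the manner of \cite{CS}.

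\begin{lemma}\label{lem:fan}
Let $r,D,d$ be positive integers with $d\ge\nabla_r(G)$, and let $K=16rDd$. Let $F_1,\dots,F_m$ be $(r,K)$-fans with ends in a set $X$. Assume that every vertex of a body of $F_j$ lies in fewer than $D$ bodies of $F_1,\dots,F_{j-1}$. Then at most $4rd|X|/D$ vertices lie in $D$ or more bodies. (Bodies are counted once for each ray.)
\end{lemma}
\begin{proof}
Put each vertex of $X$ in $Y$ independently with probability $q=1/(2rD)$. A ray with end $a$ is {\em good} if $a\in Y$, its body avoids $Y$, and every ray of an earlier fan whose body meets its body ends at $a$ or outside $Y$. This excludes from $Y$ at most $r+r(D-1)=rD$ vertices, all different from $a$. So a ray is good with probability at least $q/2$, and the expected number of good rays is at least $4dm$.

Good rays of different fans whose bodies meet have the same end. Call a vertex {\em mixed} if it lies in the bodies of two good rays with different ends. Then all the good rays through a mixed vertex belong to one fan. It follows that the mixed vertices of a good ray form an initial segment of it.

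For each fan with at least two good rays, take the ball formed by the mixed vertices of these rays. For each $a\in Y$, take the ball formed by $a$ and the non-mixed vertices of the good rays ending at $a$. These balls are disjoint and have radius at most $r$. All but at most $m$ good rays give distinct edges of the quotient. Taking expectations, $4dm-m\le d(m+q|X|)$. Hence $m\le q|X|/2$, that is, $mK\le4d|X|$. Each of the $mK$ bodies has at most $r$ vertices, and the lemma follows.
\end{proof}

Fix $G\in\Cf$ and a dyadic $R$. Put $D_r=32r^2f(r)$ and $K_r=512r^3f(r)^2$. By \eqref{eq:dyadic},
\begin{equation}\label{eq:K}
R\sum_{r\le R\text{ dyadic}}\frac{\log K_r}r=O(\Phi(2R)).
\end{equation}

Each vertex has a {\em level}, which is initially $0$ and never decreases. Let $X_i$ be the set of vertices of level at least $i$.

\begin{definition}
The {\em torso} $T_i$ has vertex set $X_i$. It has an edge $ab$ if $G$ has an $a$--$b$ path of length at most $R$ with no inner vertex in $X_i$. The {\em length} of this edge is that of a shortest such path.

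A vertex $x$ of level $i$ {\em sees} $a\in X_i$ {\em within} $t$ if $T_i$ has an $x$--$a$ path of total length at most $t$ whose inner vertices have level $i$. It is {\em crowded} if, for some dyadic $r\le2R$, it sees at least $K_r$ other vertices within $r$. The {\em view} of $x$ consists of the vertices it sees within $R$, including $x$, each with a shortest such path.
\end{definition}

For $t\le R$, seeing $a\in X_i$ within $t$ just means that $G$ has an $x$--$a$ path of length at most $t$ whose inner vertices have level at most $i$.

Let $x$ be a vertex of level $i$, crowded for the radius $r$. A {\em step} at $x$ is the following operation. Expand the paths to $K_r$ of the other vertices seen into walks of $G$. A breadth-first search in their union, not continued from vertices of $X_{i+1}$, gives an $(r,K_r)$-fan with root $x$, ends in $X_i$ and bodies outside $X_{i+1}$. Record it as a fan of {\em kind} $(i,r)$. Then raise to level $i+1$ every vertex of lower level that lies in at least $D_r$ bodies of this kind. In particular $x$ is raised.

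\begin{lemma}\label{lem:size}
After any sequence of steps, $|X_i|\le n/2^i$ for all $i$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:fan} applies to the fans of kind $(i,r)$, with $X=X_i$ and $d=f(r)$. So they have raised at most $|X_i|/(8r)$ vertices. Summing over $r$ gives $|X_{i+1}|-|X_{i+2}|\le|X_i|/4$. As $X_i$ is empty for large $i$, downward induction gives $|X_{i+1}|\le|X_i|/2$.
\end{proof}

\subsection{The algorithm}
We maintain weighted graphs $\Gamma_i$, which are possibly outdated versions of the $T_i$, with one adjacency list per vertex and length. Initially $\Gamma_0=G$ and the others are empty. Some vertices of level $i$ have a stored view, computed in $\Gamma_i$.

A {\em support} of a pair $ab\subseteq X_{i+1}$ is either an edge $ab$ of $\Gamma_i$, or a stored view of level $i$ whose paths to $a$ and $b$ have total length at most $R$. Supports are kept in doubly linked lists, one for each level, pair and length. These lists are updated whenever an edge, a view or a level changes, and the pair is then {\em marked} at level $i+1$. A level is {\em settled} if no pair is marked at it and all its vertices have stored views. Vertices are raised by one level at a time. When $z$ leaves level $j$, the stored views of level $j$ containing $z$ are discarded.

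\medskip
\begin{algorithmic}
\REQUIRE $G\in\Cf$, all levels are $0$, no view is stored.
\ENSURE All the levels are settled.
\WHILE{some level is not settled}
\STATE let $i$ be the least such level
\FORALL{pairs $ab$ marked at level $i$}
\STATE unmark $ab$
\STATE give $ab$ in $\Gamma_i$ the least length of a support (no edge if there is none)
\IF{this changes $\Gamma_i$}
\STATE discard the views of level $i$ containing $a$ or $b$ as a vertex of level $i$
\ENDIF
\ENDFOR
\IF{some $x$ of level $i$ has no stored view}
\STATE perform a step at $x$ if $x$ is crowded, and store its view otherwise
\ENDIF
\ENDWHILE
\end{algorithmic}
\medskip

\begin{theorem}\label{th:order}
Given $G\in\Cf$ and a dyadic $R$, one can compute in time $2^{O(\Phi(4R))}n$ a linear order of $V(G)$ and lists $L_r(v)$, for $v\in V(G)$ and dyadic $r\le R$, with the following properties. The list $L_r(v)$ has at most $K_r$ elements. It contains $v$, and every $w<v$ joined to $v$ by a walk of length at most $r$ whose inner vertices are greater than $v$.
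\end{theorem}
\begin{proof}
A view of level $i$ depends only on which of its members have level $i$ and on the edges at these members. So stored views remain correct for $\Gamma_i$.

Suppose that $\Gamma_j=T_j$ and level $j$ is settled. A path realizing an edge of $T_{j+1}$ either realizes an edge of $T_j$ or passes through a vertex of level $j$. Conversely, a support gives a walk with no inner vertex in $X_{j+1}$. So the least lengths of supports are the lengths in $T_{j+1}$. By induction, $\Gamma_j=T_j$ for all $j\le i$ at the end of the inner loop.

The steps are therefore legal, and by Lemma~\ref{lem:size} there are finitely many. In the absence of steps the levels become settled one after another, so the algorithm stops. Order the vertices by non-increasing level, and let $L_r(v)$ consist of the vertices that $v$ sees within $r$. Since $v$ was not crowded when its final view was stored, these lists are as required.

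For the running time, let $\alpha=\max K_r^{1/r}$ over dyadic $r\le R$, and $W=2^R\alpha^{2R}+K_{2R}$. By \eqref{eq:K}, $\log W=O(\Phi(4R))$. Let $n_i$ be the final size of $X_i$. We make three observations.

(a) {\em If the levels below $i$ are settled, a vertex $z\notin X_i$ is joined to at most $W$ vertices of $X_i$ by paths of length at most $R$ with no inner vertex in $X_i$.} Cut such a path at each vertex whose level exceeds all the preceding levels. There are at most $2^R$ sequences of segment lengths. The start of a segment of length $t$ sees its end within $t$, which leaves at most $\alpha^{2t}$ choices for that end.

(b) {\em The graph $\Gamma_i$ undergoes $O(W^2n_i)$ edge changes.} Compare it at the ends of two successive inner loops of level $i$, when it equals $T_i$. No edge has become shorter. If an edge is lengthened or deleted, an inner vertex $z$ of the path that realized it has entered $X_i$. By (a), each $z$ accounts for at most $W^2$ edges. The number of insertions is at most the number of deletions plus the final size of $T_i$. This size is at most $K_Rn_i$, since one end of each edge sees the other within $R$.

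(c) {\em A vertex $y$ of level $i$ lies in at most $K_{2R}$ stored views of level $i$.} When the last of these views was stored, its owner was not crowded, and saw the other owners within $2R$, through $y$.

By (b) and (c), $W^{O(1)}n_i$ views of level $i$ are stored or discarded, each involving at most $W^2$ supports. When $z$ leaves level $i$ we also scan its edges in $\Gamma_i$ to create supports. Each edge is scanned at most twice in this way. Thus $W^{O(1)}n_i$ marks are made at level $i+1$. There are at most $n_i$ steps at level $i$.

To test $x$, run Dijkstra's algorithm, using only edges that keep the total length at most $2R$, and stop as soon as $K_{2R}$ other vertices are found. This takes time $W^{O(1)}$. An edge of $\Gamma_i$ is expanded into a walk of $G$ by following shortest supports down the levels, so a step costs $(i+1)W^{O(1)}$ beyond the updates already counted. Finding $i$ costs $O(i+1)$, and each round handles a mark, stores a view or performs a step. The total is $W^{O(1)}\sum_i(i+1)n_i=W^{O(1)}n$.
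\end{proof}

\section{Decorated graphs}\label{sec:deco}
Fix $G\in\Cf$ and a pattern $H$ of order $k$. Put $d=K_1$, and let $R$ be the least dyadic integer with $R\ge4(d+1)k$. Apply Theorem~\ref{th:order} and number the vertices $1,\dots,n$ in the resulting order. Each vertex has fewer than $d$ smaller neighbors.

A {\em lazy walk} is a sequence $y_1,\dots,y_m$ of vertices in which consecutive terms are equal or adjacent. A {\em trace} of length $m$ is a family $(b_i)_{i\in I}$, with $\emptyset\ne I\subseteq\{1,\dots,m\}$, such that for some lazy walk each $b_i$ is adjacent to $y_i$ and smaller than all of $y_1,\dots,y_m$. The next lemma is the source of $\Phi$.

\begin{lemma}\label{lem:trace}
Given its largest vertex, a trace of length $m\le R/4$ can be described by $O(m\,\Phi(2R)/R)$ bits. It is recovered from them in polynomial time, using the lists $L_r$.
\end{lemma}
\begin{proof}
Rank $I$ by the values $b_i$, breaking ties arbitrarily. Write down $I$ and the index of highest rank. For any other $i\in I$, let $j$ be a nearest index of higher rank, and let $\rho$ be dyadic with $\rho\le|i-j|<2\rho$. The walk $b_j,y_j,\dots,y_i,b_i$ shows that $b_i\in L_{4\rho}(b_j)$. Write down $\rho$, $j-i$ and the position of $b_i$ in this list, using $O(\log K_{4\rho})$ bits.

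The indices with a given $\rho$, together with the index of highest rank, are pairwise at least $\rho$ apart. So at most $m/\rho$ indices have this $\rho$. Now sum over $\rho$ and use \eqref{eq:K}.
\end{proof}

We treat ordinary and induced copies together.

\begin{definition}
A {\em decorated graph} $Q$ is a graph isomorphic to an induced subgraph of $H$, with a set of {\em labels} $\lambda(u)\subseteq V(G)$ at each vertex $u$. Isomorphisms must preserve $\lambda$. The set of all labels is $\Lambda(Q)$, and the {\em top} of $Q$ is its largest label, or $0$ if there is none.

An {\em embedding} of $Q$ is an injective homomorphism $\varphi$ to $G$ such that $\varphi(u)$ is adjacent to all of $\lambda(u)$. In the induced case it must also preserve non-edges. A {\em placement} is a map whose restriction to each component is an embedding.

We call $Q$ {\em feasible at} $v\in V(G)$ if it has a placement whose image induces a connected graph and lies above all the labels, and $v$ is either the least vertex of this image or the top of $Q$.
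\end{definition}

Working up to isomorphism is essential in the next lemma. It replaces the $k!$ arrangements of the components by $2^{\Psi(k)+O(k)}$.

\begin{lemma}\label{lem:list}
For each $v$ one can compute in time $2^{O(\Phi(2R))}$ a list containing, up to isomorphism, all the connected decorated graphs feasible at $v$. If $H\in\Cf$, the same holds for all decorated graphs feasible at $v$, with time $2^{O(\Phi(2R)+\Psi(k))}$.
\end{lemma}
\begin{proof}
We give a short description of each feasible $Q$. The list is obtained by decoding all bit strings of that length.

A connected graph of order $s$ has a lazy walk with at most $(d+1)s$ terms which visits each vertex at least $d$ times. Fix one for each isomorphism type of connected induced subgraph of $H$. The labels of $u$ are smaller neighbors of $\varphi(u)$, so such a walk has room for all the labels. The description has five parts.
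\begin{enumerate}
\item A set $C\subseteq V(H)$ such that $H[C]$ is the underlying graph. This takes $k$ bits.
\item The set $\Lambda(Q)$. If it is not empty, its largest element lies in $L_R(v)$, and it is the set of vertices of a trace along the connected image. This takes $O(\Phi(2R))$ bits.
\item The multiset of the tops of the components. As $|\Lambda(Q)|\le dk$, this takes $O(k)$ bits. Sort the components by their tops.
\item The orders and the isomorphism types of the underlying graphs of the sorted components. The graph $H[C]$ has at most $\min(\gamma(s),k)$ types of components of order $s$, and $\log\min(\gamma(s),k)\le s\Psi(k)/k$. So this takes $\Psi(k)+O(k)$ bits. This part is omitted for connected $Q$.
\item For each component having labels, a trace along the image of its fixed walk which lists $\lambda(u)$ at the visits to $u$. The tops are known, so this takes $O(\Phi(2R))$ bits in all.\qedhere
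\end{enumerate}
\end{proof}

\section{Application to the subgraph isomorphism problem}\label{sec:alg}
Both algorithms process the vertices $v=n,n-1,\dots,1$. The {\em candidates} at $v$ are the non-empty members of the list of Lemma~\ref{lem:list} whose top is smaller than $v$, one from each isomorphism class. For each candidate $Q$ we compute a contribution. If it is not empty or zero, we add it to the entry of $Q$ in a table held by the top of $Q$. Every entry of the table of a vertex $b$ will be feasible at $b$, so Lemma~\ref{lem:list} also bounds the size of this table. The table of $0$ has at most $2^k$ entries. Tables can therefore be searched exhaustively.

Two sets of vertices of $G$ are {\em compatible} if they are disjoint and, in the induced case, no edge joins them.

\subsection{Deciding}
Let $N^-(P)$ be the set of smaller neighbors of vertices of $P$. In the induced case, $P$ and $Y$ are compatible exactly when
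\[
(P\times\{0\})\cup(N^-(P)\times\{1\})\quad\text{and}\quad
((Y\cup N^-(Y))\times\{0\})\cup(Y\times\{1\})
\]
are disjoint. So in both cases Lemma~\ref{lem:rep} {\em reduces} a family of sets of size at most $k$ to $2^{O(k)}$ members, keeping a member compatible with each $Y$ of size at most $k$ that had one.

\begin{theorem}\label{th:decide}
There is a constant $c$ and a deterministic algorithm which, given $G\in\Cf$ of order $n$ and $H$ of order $k$, decides in time $2^{\Phi(ck)}n$ whether $G$ contains a copy of $H$. The same holds for induced copies.
\end{theorem}
\begin{proof}
Consider connected $Q$ with $\|Q\|:=|V(Q)|+|\Lambda(Q)|\le k$. Let $\cF(Q)$ be the family of the images of its embeddings lying above its top. In the induced case we also require that $\varphi(u)$ have no neighbor in $\Lambda(Q)\setminus\lambda(u)$.

Let $v$ exceed the top of $Q$. The members of $\cF(Q)$ with least vertex $v$ arise as follows. Choose $u$ with $\lambda(u)\subseteq N(v)$, or with $\lambda(u)=N(v)\cap\Lambda(Q)$ in the induced case. Add the label $v$ to the neighbors of $u$ and delete $u$. The resulting components $Q_1,\dots,Q_t$ all have top $v$. Take $\{v\}\cup P_1\cup\dots\cup P_t$, where the sets $P_i\in\cF(Q_i)$ are pairwise compatible and $P_i$ is compatible with $\Lambda(Q)\setminus\Lambda(Q_i)$.

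For each connected candidate we form these unions from the families in the table of $v$. We add one component at a time and reduce after each. We add the result to the entry of $Q$ and reduce again.

We claim that the final entry of $Q$ has a member compatible with $Y$ whenever $\cF(Q)$ has one and $|Y|\le k-\|Q\|$. Use induction on $|V(Q)|$, and decompose such a member as above. The set formed by $Y$, by $\Lambda(Q)\setminus\Lambda(Q_i)$ and by the $P_j$ with $j\ne i$ has size at most $k-\|Q_i\|$. So the $P_i$ can be replaced in turn by stored sets. Each later reduction keeps a partial union compatible with $Y$ and with the remaining $P_j$. This proves the claim.

Finally we combine in the same way the entries of the components of $H$ in the table of $0$. The time spent at each vertex is $2^{O(\Phi(2R))}$, and $R=O(k)$.
\end{proof}

\subsection{Counting}
Now no partial solution may be dropped. We use the Mayer expansion (see \cite{SS}), by which the logarithm of a generating function involves only connected configurations. Patel and Regts \cite{PR} use the same principle for graphs of bounded degree.

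For $Q$ with top at most $v$, let $Z_v(Q)$ be the number of embeddings into $\{v+1,\dots,n\}$. For a set $B$ of components, let $Q_B$ be their union. Define $\kappa_v$ on non-empty decorated graphs, recursively, by
\begin{equation}\label{eq:cum}
Z_v(Q)=\sum_\pi\prod_{B\in\pi}\kappa_v(Q_B),
\end{equation}
where $\pi$ ranges over the partitions of the set of components. If the top of $Q$ is smaller than $v$, put $\delta_v(Q)=\kappa_{v-1}(Q)-\kappa_v(Q)$. Then $\kappa_b(Q)=\sum_{v>b}\delta_v(Q)$ for $Q$ with top $b$.

\begin{lemma}\label{lem:mayer}
If $\delta_v(Q)\ne0$, then $Q$ is feasible at $v$, and also at its top if this is not $0$.
\end{lemma}
\begin{proof}
The {\em conflict graph} of a placement joins two components if their images are not compatible. A placement is an embedding exactly when this graph has no edge. The indicator of this event is $\sum_J(-1)^{|E(J)|}$, over the spanning subgraphs $J$ of the conflict graph. Group the terms by the components of $J$ and compare with \eqref{eq:cum}. We find that $\kappa_v(Q)$ is the sum, over the placements into $\{v+1,\dots,n\}$, of $\sum_{J\text{ connected}}(-1)^{|E(J)|}$. This weight does not depend on $v$, and vanishes unless the image is connected. So only placements with connected image and least vertex $v$ contribute to $\delta_v(Q)$.
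\end{proof}

Let $Z_v^*(Q)$ be the sum in \eqref{eq:cum} restricted to the partitions in which every $Q_B$ has top $v$. In particular $Z_v^*(\emptyset)=1$. For $Q$ with top smaller than $v$, let $Q^{u,Y}$ be $Q-u$ with the label $v$ added to the vertices of $Y$, and put
\begin{equation}\label{eq:E}
E_v(Q)=\sum_{u:\ \lambda(u)\subseteq N(v)}\ \sum_Y(-1)^{|Y|-\deg_Q u}\,Z_v^*(Q^{u,Y}).
\end{equation}
Here $Y=N_Q(u)$ in the ordinary case. In the induced case $Y$ ranges over the sets with $N_Q(u)\subseteq Y\subseteq V(Q)\setminus\{u\}$.

\begin{lemma}\label{lem:rec}
For non-empty $Q$ with top smaller than $v$,
\[E_v(Q)=\sum_\pi\prod_{B\in\pi}\delta_v(Q_B).\]
\end{lemma}
\begin{proof}
The difference $Z_{v-1}(Q)-Z_v(Q)$ counts the embeddings with least vertex $v$. It is given by \eqref{eq:E} with $Z_v$ in place of $Z_v^*$: the vertex $u$ is the one mapped to $v$, and in the induced case the sum over $Y$ is an inclusion--exclusion over the unwanted edges at $v$.

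Expand $Z_v(Q^{u,Y})$ by \eqref{eq:cum}. The parts without the label $v$ are unions of unchanged components of $Q$. Collecting them gives
\[
Z_{v-1}(Q)=Z_v(Q)+\sum_{B\ne\emptyset}E_v(Q_B)\,Z_v(Q-Q_B).
\]
Take one variable of square zero for each component of $Q$, and write $\hat g=\sum_{B\ne\emptyset}g(Q_B)x^B$. The last identity, applied to every $Q_B$, reads $1+\hat Z_{v-1}=(1+\hat E_v)(1+\hat Z_v)$. Equation \eqref{eq:cum} reads $1+\hat Z_v=\exp\hat\kappa_v$. Hence $1+\hat E_v=\exp\hat\delta_v$, as claimed.
\end{proof}

\begin{algorithmic}
\REQUIRE $H\in\Cf$, all tables are empty (a missing entry is $0$).
\ENSURE The table of each $b$ holds $\kappa_b(Q)$ for all $Q$ with top $b$.
\FOR{$v=n$ down to $1$}
\FORALL{candidates $Q$ at $v$}
\STATE compute all the $E_v(Q_B)$ by \eqref{eq:E} from the table of $v$
\STATE compute $\delta_v(Q)$ by Lemma~\ref{lem:rec}
\STATE if $\delta_v(Q)\ne0$, add it to the entry of $Q$ in the table of its top
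\ENDFOR
\ENDFOR
\end{algorithmic}

\begin{theorem}\label{th:count}
There is a constant $c$ and a deterministic algorithm which, given $G\in\Cf$ of order $n$, a set $S\subseteq V(G)$ and $H$ of order $k$, counts the copies of $H$ in $G$ that meet $S$ in time $2^{\Phi(ck)+\Psi(ck)}n$. The same holds for induced copies.
\end{theorem}
\begin{proof}
By subtracting the count for $G-S$, we may assume $S=V(G)$. By Theorem~\ref{th:decide} we may assume that $H$ occurs in $G$, so $H\in\Cf$. Run the algorithm above. By Lemma~\ref{lem:mayer} no non-zero $\delta_v(Q)$ is missed, so the table of $v$ is complete when $v$ is processed.

A sum over partitions is evaluated, or inverted, with $2^{O(k)}$ operations, by recursion on the part containing the first component. The integers have $k^{O(1)}\log n$ bits. So each vertex costs $2^{O(\Phi(2R)+\Psi(k))}$. The table of $0$ and \eqref{eq:cum} give the number $Z_0(H)$ of embeddings. We divide it by the number of automorphisms of $H$, which the same algorithm computes with $G=H$.
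\end{proof}

\section{Lower bounds}\label{sec:lower}
The Exponential Time Hypothesis (ETH) \cite{IP} states that, for some $\delta>0$, satisfiability of 3-CNF formulas with $N$ variables cannot be decided in time $O(2^{\delta N})$. In this section we assume that
\begin{equation}\label{eq:lin}
g(r)=f(r)/(r+1)\ \text{ is non-decreasing and }\ g(0)\ge32.
\end{equation}

\subsection{The common frame}
Fix $q\ge3$. Split the variables of a formula into $q$ groups of at most $b=\lceil N/q\rceil$. The {\em nodes} are the groups and the triples of groups. The {\em options} of a group are its assignments. The options of a triple are the assignments of its variables which satisfy all the clauses on these variables. A {\em link} is a pair formed by a group and a triple containing it. Satisfying assignments correspond to choices of one option per node that agree along all the links.

Each link receives an interval of $m$ consecutive {\em layers}, and these intervals partition $\{1,\dots,p\}$. We shall encode the assignments of the group of a link injectively by words indexed by its interval. An option of a node then has a {\em letter} at every layer of every link at this node.

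We construct bipartite graphs $G_0,H_0$ without isolated vertices, vertex-colored with a number of colors depending only on $q$, and consider color-preserving copies. To remove the colors, attach a private cycle of length $2j+1$ at each vertex of color $j$. These are the only odd cycles of the resulting graphs $G,H$. So the copies of $H$ correspond bijectively to those of $H_0$, and induced copies to induced copies. By Lemma~\ref{lem:blocks}, $G\in\Cf$ provided every block of $G_0$ has $\nabla_r\le f(r)-1$ for all $r$.

\subsection{The exponent $\Phi$}
\begin{lemma}\label{lem:low1}
Let $h$ be dyadic with $\Phi(h)\ge12b$. There are $H$ of order $O_q(h)$ and $G\in\Cf$ of order $O_q(2^{3b}h)$ such that $G$ contains a copy of $H$ if and only if the formula is satisfiable. Every copy is induced.
\end{lemma}
\begin{proof}
Take $m=16h$. Let $t^*$ be the largest power of two dividing $t$. The letters at layer $t$ form a set $A_t$ of $2^{\beta(t)}$ vertices, where
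\[\beta(t)=\min\bigl(b,\ \lfloor\log g(\lfloor t^*/8\rfloor)\rfloor-4\bigr).\]
For each dyadic $\rho\le h$, an interval has $h/\rho$ layers with $t^*=8\rho$. We have $\lfloor x\rfloor-4\ge x/6$ for $x\ge5$, and $\sum_\rho\log(\rho+1)/\rho\le4\le\log g(1)$. So either some $\beta(t)$ in the interval equals $b$, or by \eqref{eq:dyadic} the sum of $\beta(t)$ over the interval is at least
\[
\frac h6\sum_\rho\frac{\log g(\rho)}\rho\ge\frac h{12}\sum_\rho\frac{\log f(\rho)}\rho\ge\frac{\Phi(h)}{12}\ge b.
\]
Thus the encodings exist.

For each option, $G_0$ has a path with one vertex in each layer. Its vertex in layer $t$ is joined to its letter in $A_t$, if it has a letter there. Unused letters are deleted. The letters have one color. Each node has two colors, one for the first vertices of its paths and one for the others. The graph $H_0$ is built in the same way, with one option per node and one letter per layer. A copy of $H_0$ is a choice of one path per node such that the letters agree, and it is induced.

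Among $6r+2$ consecutive layers, at most one has $t^*\ge8(r+1)$, and the others have $|A_t|\le g(r)/16$. Deleting all the sets $A_t$ but one from these layers leaves a forest. So they induce a graph of tree-width at most $(6r+2)g(r)/16$. Lemma~\ref{lem:layers} gives $\nabla_r(G_0)\le(3r+1)g(r)/4\le f(r)-1$.
\end{proof}

\subsection{The exponent $\Psi$}
Here the letters are isomorphism types of small graphs, a device used in \cite{BNZ}. A word is the order in which the components of the pattern are placed. Nothing forces different components to choose the same option, but interpolation extracts the terms in which they do.

\begin{lemma}\label{lem:low2}
Suppose that $\Cf$ contains $M$ pairwise non-isomorphic connected graphs with $s$ vertices and equally many edges. Let $m$ be a multiple of $M$ with $M^{m/2}\ge2^b$. Then the number of satisfying assignments can be computed from the numbers of copies of one graph $H$, of order $O_q(ms)$, in $O_q(m)$ graphs of $\Cf$, each of order $O_q(2^{3b}m^2s)$. All these copies are induced.
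\end{lemma}
\begin{proof}
The letters are the $M$ graphs. Call a word {\em balanced} if it uses each letter $m/M$ times. There are at least $(M!)^{m/M}\ge M^{m/2}$ balanced words, and we encode by such words. For a letter $\tau$, let $\tau'$ be $\tau$ with each edge subdivided three times and with a fixed root. Two colors are reserved for its original and subdivision vertices.

Let $z\ge1$. The graph $G_0(z)$ has one {\em hub} $a_t$ in each layer, colored by its link. For each option it has $z$ paths $x_0y_1x_1\dots y_px_p$. Each node has one color for its $x$'s and one for its $y$'s. Every $y_t$ is joined to $a_t$. If the option has the letter $\tau$ at layer $t$, then $y_t$ is also joined to the root of a private copy of $\tau'$.

Put $x_t,y_t$ in layer $t$. The hubs and the paths induce on $6r+2$ consecutive layers a graph of tree-width at most $6r+3$, so they form a graph with $\nabla_r\le12r+6\le f(r)-1$. By Lemma~\ref{lem:subdiv} and \eqref{eq:lin}, also $\nabla_r(\tau')\le f(r)-1$. So the blocks of $G_0(z)$ satisfy the required bound.

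For each link and letter $\tau$, the graph $H_0$ has $m/M$ components of the following form. There is a center with the color of the link. For each node there is an {\em arm} $xyx'$ in the colors of this node, with $y$ joined to the center. For the two nodes of the link, $y$ is also joined to the root of a private copy of $\tau'$.

A copy of $H_0$ uses every hub. It therefore assigns a letter $\theta(t)$ to each layer, and $\theta$ is balanced on each interval. For each node and each $t$, it uses the arm $x_{t-1}y_tx_t$ of some path of this node. If this path has a letter at $t$, that letter is $\theta(t)$, since the letters are non-isomorphic and have the same order and size. The arms are disjoint exactly when consecutive layers use different paths. Conversely, each such choice gives exactly one copy, and this copy is induced.

The number of copies is thus $\sum_\theta\prod_\nu P_{\nu,\theta}(z)$, where $P_{\nu,\theta}(z)$ counts the admissible sequences of paths of the node $\nu$. Inclusion--exclusion over the equalities between consecutive paths gives
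\[
P_{\nu,\theta}(z)=\sum_{j=1}^p(-1)^{p-j}z^j\sum_{I_1,\dots,I_j}\ \prod_{i=1}^j o_{\nu,\theta}(I_i).
\]
Here $I_1,\dots,I_j$ ranges over the partitions of the layers into $j$ intervals, and $o_{\nu,\theta}(I)$ is the number of options of $\nu$ whose letters in $I$ agree with $\theta$.

Each $P_{\nu,\theta}$ has constant term $0$ and linear coefficient $(-1)^{p-1}o_{\nu,\theta}(\{1,\dots,p\})$. Let $e$ be the number of nodes. Then the number of copies is a polynomial in $z$ of degree at most $ep$, whose coefficient of $z^e$ is, up to sign, the number of satisfying assignments. Interpolate from $z=1,\dots,ep+1$.
\end{proof}

\begin{theorem}\label{th:lower}
Assume ETH and \eqref{eq:lin}. For every $c\ge1$ there is $\varepsilon>0$ such that, for $G\in\Cf$ of order $n$ and $H$ of order $k$,
\begin{itemize}
\item no algorithm decides whether $G$ contains a copy of $H$ in time $O(2^{\Phi(\varepsilon k)}n^c)$;
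\item no algorithm counts these copies in time $O(2^{\Phi(\varepsilon k)+\Psi(\varepsilon k)}n^c)$.
\end{itemize}
The same holds for induced copies.
\end{theorem}
\begin{proof}
Fix $q\ge3$ with $q>(24+3c)/\delta$, and let $N$ be large. For counting, let $h$ be the least dyadic integer with $\max(\Phi(h),\Psi(h))\ge12b$. As $\Phi(h)\ge6h$, we have $2\le h\le4b$. If $\Phi(h)\ge12b$, apply Lemma~\ref{lem:low1}.

Otherwise $\Psi(h)\ge12b>6h$. Let $s$ attain the maximum in $\Psi(h)$, and put $\mu=\min(\gamma(s),h)$. Then $\mu>2^{6s}$. So $M=\lfloor\sqrt\mu\rfloor$ satisfies $\mu^{1/3}\le M\le\mu/s^2$, and some $M$ connected graphs of order $s$ in $\Cf$ have equally many edges. As $sM\le h$, there is a multiple $m$ of $M$ between $h/s$ and $2h/s$. Then $\frac m2\log M\ge\Psi(h)/6\ge b$, and Lemma~\ref{lem:low2} applies.

In both cases the pattern has order $k\le c_qh$, for a constant $c_q$. Moreover $m\le64b$ and $s\le\log N$. In time $2^{o(N)}$ we can inspect all the parameters in these ranges, and all the graphs of order at most $\log N$, and choose the construction with the smallest pattern among those which have enough words.

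Put $\varepsilon=1/(2c_q)$. By the minimality of $h$, $\Phi(\varepsilon k)+\Psi(\varepsilon k)<24b$. So the supposed algorithm decides satisfiability in time $2^{(24+3c)b+o(N)}$, contradicting ETH. For deciding, take the least dyadic $h$ with $\Phi(h)\ge12b$ and use Lemma~\ref{lem:low1} alone.
\end{proof}

\section{Vertex separators and the value of $\Psi$}\label{sec:sep}
It remains to estimate $\gamma$. We follow Dvo\v r\'ak and Norine \cite{DN}, who bounded the number of graphs in a class from above by separators (for expansion $2^{O(r^a)}$ with $a<1/3$) and from below by subdivided cubic graphs. The ball growing is as in \cite{PRS}. The additional ingredient is Lemma~\ref{lem:fan}, which makes the order of the pieces independent of the order of the graph.

\begin{lemma}\label{lem:div}
Let $\log f(r)=O(r^a)$ with $0<a<1$. There is a constant $c$ such that, for $r\ge1$, every $G\in\Cf$ of order $n\ge2^{cr^a}$ has a set $A$ of at most $n/r$ vertices and $O(n/r)$ subgraphs $G_i$ of order at most $2^{cr^a}$ with the following properties:
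\begin{itemize}
\item each vertex outside $A$ lies in exactly one $G_i$;
\item $\sum_i|V(G_i)\cap A|=O(n/r)$;
\item all but $O(nr^{a-1})$ edges lie in some $G_i$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $d=f(2r)$, $D=4r^2d^3$ and $K=16rDd$, and choose $c$ with $3K\le2^{cr^a}$ for all $r\geq 1$. As long as possible, choose an $(r,K)$-fan whose bodies avoid the set $A$ of vertices lying in at least $D$ bodies chosen so far. By Lemma~\ref{lem:fan}, in the end $|A|\le n/(rd^2)$. Now any ball of $G-A$ of radius less than $r$ has, together with its neighbors in $G$, at most $K$ vertices.

We cut $G-A$ into {\em pieces}. In what remains of it take a vertex $x$, and let $w(j)$ be the number of vertices and edges of the subgraph induced by the vertices within distance $j$ of $x$. As $w(0)=1$ and $w(r)\le K^2$, some $j<r$ has $w(j+1)\le K^{2/r}w(j)$. Remove this ball of radius at most $j$ as a piece. This cuts at most $(K^{2/r}-1)w(j)=O(r^{a-1})w(j)$ edges. The edges cut and the edges of $G[A]$ number $O(nr^{a-1})$.

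Build a graph $J$ on $A$ by considering the pieces in turn. If a piece has two neighbors in $A$ not yet adjacent in $J$, join them and call the piece {\em special}. Merging each special piece with one of these two neighbors exhibits $J$ as a subgraph of a quotient by balls of radius at most $2r$. So $J$ is $2d$-degenerate and there are at most $d|A|$ special pieces. In the quotient by the special pieces and the vertices of $A$ there are at most $d(d+1)|A|\le2n/r$ edges. Each special piece, with its neighbors in $A$, induces one $G_i$.

The neighbors in $A$ of any other piece form a clique of $J$. By degeneracy, there are at most $|A|+1$ sets of size at most $2d+1$ such that each clique lies in one of them. Assign each of these pieces to such a set. Merge the pieces assigned to one set into groups of at most $2K$ vertices, all but one having at least $K$. Each group, with its neighbors in $A$, induces one $G_i$. We conclude since $(2d+1)(|A|+1+n/K)=O(n/r)$.
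\end{proof}

\begin{theorem}\label{th:psi}
For every $f$ we have $\Psi(k)=O(k\log\log k)$. If $\log f(r)=O(r^a)$ with $a<1/2$, then $\Psi(k)=O(k)$. If $f(0)\ge32$ and $\log f(r)=\Theta(r^a)$ with $1/2<a<1$, then $\Psi(k)=\Theta(k(\log\log k)^{2-1/a})$.
\end{theorem}
\begin{proof}
The terms of $\Psi(k)$ with $s>\log k$ are at most $k$. So for the upper bounds it suffices to bound $(\log\gamma(s))/s$ for $s\le\log k$. A graph of order $s$ in $\Cf$ has $O(s)$ edges, so $\log\gamma(s)=O(s\log s)$. This gives the first claim.

Let $\log f(r)=O(r^a)$ with $0<a<1$, and take $c$ from Lemma~\ref{lem:div}. Let $\eta(r)$ be least such that, for every $n\le2^{cr^a}$, the class $\Cf$ has at most $2^{\eta(r)n}$ graphs of order $n$ up to isomorphism. Suppose $2^{cr^a}<n\le2^{c(2r)^a}$. A graph of order $n$ is determined by the types of the $G_i$, whose orders sum to at most $(1+O(1/r))n$, and by $O(nr^{a-1})$ integers of $O(r^a)$ bits. These integers give $|A|$, the orders of the $G_i$, their vertices in $A$ and the remaining edges. Hence
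\[\eta(2r)\le(1+O(1/r))\,\eta(r)+O(r^{2a-1}).\]
Iterate over dyadic $r$. If $a<1/2$ then $\eta$ is bounded. If $a>1/2$ then $\eta(r)=O(r^{2a-1})$, that is, $\log\gamma(s)=O(s(\log s)^{2-1/a})$.

For the lower bound, there are $2^{\Omega(p\log p)}$ non-isomorphic connected cubic graphs of large even order $p$. Replace their edges by paths of length $\ell$. A ball of radius $r$ now has at most $\min(4\cdot2^{r/\ell},p)$ vertices of degree $3$. Therefore $\nabla_r\le6\cdot2^{\min(r/\ell,\log p)}$. For a suitable $\ell=\Theta((\log p)^{1/a-1})$ and all $r$,
\[\min(r/\ell,\log p)\le(r/\ell)^a(\log p)^{1-a}\le\tfrac13\log f(r).\]
As $6f(r)^{1/3}\le f(r)$, these graphs belong to $\Cf$. They have order $s=\Theta(p\ell)$. Taking $p=\Theta(\sqrt{\log k})$ gives $\Psi(k)=\Omega(k(\log p)/\ell)=\Omega(k(\log\log k)^{2-1/a})$.
\end{proof}

\begin{corollary}\label{cor:table}
Let $f$ satisfy \eqref{eq:lin} and grow as in a row of the table in the introduction, and let $e(k)$ be an entry of this row. The corresponding problem can be solved in $\Cf$ in time $2^{O(e(k))}n$. Under ETH it cannot be solved in time $2^{o(e(k))}n^{O(1)}$.
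\end{corollary}
\begin{proof}
The sum in \eqref{eq:def} gives the order of $\Phi$, and Theorem~\ref{th:psi} then gives that of $\Phi+\Psi$. In each case $e(\varepsilon k)=\Theta(e(k))$ for fixed $\varepsilon>0$. Apply Theorems~\ref{th:decide}, \ref{th:count} and~\ref{th:lower}.
\end{proof}

Every class with polynomial expansion is contained in a class $\Cf$ of the first row, so copies can be counted in it in time $2^{O(k)}n$. For $\log f(r)=\Theta(\sqrt r)$, Theorems~\ref{th:count} and~\ref{th:lower} still match, but the proof above only places their common exponent between $k$ and $k\log\log\log k$.

\end{document}
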